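# Approximating the Max-Min Capacity of an Eight-User Gaussian Interference Channel Is NP-Hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the largest rate that all users of a Gaussian interference channel can achieve simultaneously, with no restriction on the coding scheme. For two users this max-min capacity is known to within one bit. We show that for eight single-antenna users it is NP-hard to approximate within any constant number of bits, and even within $(\log\mathrm{SNR})^{1-\varepsilon}$ bits for every $\varepsilon>0$. The size of the network is fixed, and the whole instance is carried by the digits of the channel gains. We also show that when the gains are integer polynomials in one growing parameter, it is undecidable whether the max-min capacity attains a prescribed high-SNR slope.

## I. Introduction

In an interference network, several transmitters share one medium and each sends an independent message to its own receiver. The standard measure of fairness is the minimum of the users' rates. This paper asks whether the best possible value of that minimum can be computed, even roughly, when the network is small.

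The question is well understood for linear transceivers that treat interference as noise. With single antennas, the max-min problem is a power control problem and is solvable in polynomial time [1]. Liu, Dai and Luo [2] proved NP-hardness for single-stream MIMO links. Razaviyayn, Hong and Luo [3] proved it with two antennas per node and no restriction on the number of streams. These reductions let the number of users grow, and they concern a restricted class of codes.

For unrestricted codes, much of the progress has come from approximating capacity within a number of bits that does not depend on the gains. Etkin, Tse and Wang [4] obtained a one-bit gap for two users. Constant gaps are also known for two-user MIMO channels [5], many-to-one and one-to-many channels [6], channels with sufficiently weak cross links [7], and symmetric channels outside an outage set [8]. For single-source relay networks, the gap to the cut-set bound depends only on the size of the network [9]. A central open problem is whether the general $K$-user interference channel admits such an approximation, with a gap that may depend on $K$.

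Two kinds of difficulty are known. First, the degrees of freedom depend on the arithmetic of the gains [10]–[12]. This does not exclude an efficient approximation, because arithmetic quantities such as those in [8] can be computed efficiently in fixed dimension. Second, Wydaeghe [13] showed that the sum capacity can be a noncomputable number for a large fixed number of users. That result excludes computation to arbitrary precision, but it leaves room for a gap that depends on $K$.

This paper shows that no efficient approximation exists for eight users, unless P = NP. Its two main results are as follows.

1. For every fixed $K\ge 8$ and $\varepsilon>0$, it is NP-hard to approximate the max-min capacity of the single-antenna channel within $(\log\mathrm{SNR})^{1-\varepsilon}$ bits (Theorem 1). The exponent cannot be raised to one, since the answer zero is always within $\log\mathrm{SNR}$ bits.
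2. For the same $K$, and gains that are integer polynomials in a parameter $\rho$, it is undecidable whether the max-min capacity reaches a given slope in $\log\rho$ (Theorem 2).

In the construction, two users are forced to occupy a periodic set of signal levels. The levels left free allow scalar gains to act as arbitrary matrices on the signals of two other users. Those signals are then forced to encode a representation of a finitely presented group. The main work is to prove this rigidity for arbitrary input laws, with errors that are polynomial in the instance and independent of the block length.

Several ingredients come from earlier work. The digit model follows the deterministic models of [9], [14], [15]. Sumset inequalities were applied to interference channels in [10], [12], and the entropy versions used here are standard [16], [17]. Encoding a word problem by entropy constraints is due to Kühne and Yashfe [18], [19]. The reduction from satisfiability uses Barrington's theorem [20].

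Section II states the model, and Section III replaces it by a digit channel. Section IV constructs the eight-user network and proves NP-hardness. Section V proves undecidability. The longer proofs are in the Appendix.

*Notations:* Logarithms have base two. Among digit positions, $[a,b)$ denotes the integers $i$ with $a\le i<b$. We write $\mathbb Z_q=\mathbb Z/q\mathbb Z$. For an integer polynomial $a$, $\|a\|_1$ is the sum of the absolute values of its coefficients. For random elements of an abelian group, $X\oplus Y$ is the sum of independent copies of $X$ and $Y$.

## II. System Model and Problem Formulation

Receiver $k$ of the $K$-user real Gaussian interference channel observes

$$y_k=\sum_{j=1}^K h_{kj}x_j+z_k,\qquad k=1,\dots,K.$$

The noises are independent, white and standard Gaussian. Every transmitter has average power at most one. The matrix $\mathbf H=(h_{kj})$ is constant and known to all nodes. We put $\mathrm{SNR}=\max\{2,\max_{k,j}h_{kj}^2\}$.

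The *max-min capacity* $C(\mathbf H)$ is the supremum of the rates that all users can achieve simultaneously with vanishing error probability. Fano's inequality and random coding over blocks give the standard expression [21]

$$C(\mathbf H)=\sup_{n}\ \sup_{x_1,\dots,x_K}\ \min_k\ \frac1n I(x_k;y_k). \tag{1}$$

Here the $x_j$ are independent random vectors in $\mathbb R^n$ with $\mathbb E\|x_j\|^2\le n$.

The problem is to approximate $C(\mathbf H)$ within a prescribed additive error. The number $K$ is fixed, and the input is an integer matrix $\mathbf H$ written in binary.

## III. The Max-Min Capacity and Its Digit Reformulation

A *digit channel* is specified by polynomials $a_{kj}\in\mathbb Z[t]$ and positive integer depths $L_k\ge\deg a_{kj}$. Fix a base $q\ge2$ and a block length $n$, and put $A=\mathbb Z_q^n$. The inputs are independent random power series $X_j=\sum_{i\ge0}X_{j,i}t^i$ with digits $X_{j,i}\in A$. Receiver $k$ observes

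$$Y_k=\sum_j a_{kj}X_j \bmod t^{L_k}.$$

Except in the proof of Lemma 1, entropies are measured in units of $n\log q$ bits, so that a uniform digit has entropy one. The rate of user $k$ is

$$r_k=I(X_k;Y_k)=H(Y_k)-H\Big(\sum_{j\ne k}a_{kj}X_j\bmod t^{L_k}\Big). \tag{2}$$

Let $c_q$ be the supremum of $\min_k r_k$ over all $n$ and all independent inputs.

**Lemma 1.** *Let $K=8$, $L_{\max}=\max_kL_k$ and $\Lambda=2+\sum_{k,j}\|a_{kj}\|_1$. Suppose that $|h_{kj}-q^{L_k}a_{kj}(1/q)|\le1$ for all $k,j$. Then*

$$|C(\mathbf H)-c_q\log q|\le C_0L_{\max}\log\Lambda,$$

*where $C_0$ is an absolute constant.*

*Proof:* Entropies in this proof are in bits. An integer variable with second moment $\sigma^2$ has entropy $O(\log(2+\sigma))$. The integer parts of the inputs in (1) therefore have total entropy $O(n)$. Replacing every input by its fractional part decreases each mutual information by at most $O(n)$. We may thus assume that all input entries lie between zero and one, which also ensures the power constraints.

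Write $x_j=\sum_iX_{j,i}q^{-i-1}$ in base $q$. This identifies such inputs with inputs of the digit channel. Fix $k$, and let $b_l$ be the coefficient of $t^l$ in $\sum_ja_{kj}X_j$, computed over the integers. Its entries have absolute value at most $\Lambda(q-1)$. Hence

$$y_k=u+e+z_k,\qquad u=\sum_{l<L_k}b_lq^{L_k-1-l},\qquad\|e\|_\infty\le\Lambda+8.$$

The carries $b^*=(\lfloor b_l/q\rfloor)_{l<L_k}$ have entropy at most $nL_k\log(2\Lambda+1)$. Given $b^*$, each of $u$ and $Y_k$ determines the other. Giving $u$ and $e+z_k$ to the receiver separately yields

$$I(x_k;y_k)\le I(x_k;Y_k)+H(b^*)+\frac n2\log\big(1+(\Lambda+8)^2\big).$$

In the other direction, $u=\lfloor y_k\rfloor-\lfloor e+z_k\rfloor$, so

$$I(x_k;Y_k)\le I(x_k;y_k)+H(b^*)+H(\lfloor e+z_k\rfloor).$$

The last term is $O(n\log\Lambda)$, and the lemma follows from (1). ∎

The error in Lemma 1 does not depend on $q$. Any gap in $c_q$ that is uniform in $q$ therefore becomes a large gap in bits when the base is large.

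## IV. NP-Hardness of Approximating the Max-Min Capacity

We first describe the algebraic problem that the network will test.

A *table* consists of a finite alphabet with two distinguished letters $\mathsf e,\mathsf j$, and a list of rules $ab=c$, where $a,b,c$ are letters.

- A *solution* assigns integer $n\times n$ matrices $M_a$ to the letters, for some $n\ge1$. It must satisfy $M_{\mathsf e}=\mathbf I$, $M_{\mathsf j}=-\mathbf I$, and $M_aM_b=M_c$ for every rule.
- A *refutation of length $\ell$* transforms the word $\mathsf j$ into the word $\mathsf e$ in $\ell$ steps. Each step replaces an occurrence of one side of a rule by the other side.

For a group presentation, a *derivation* of a word $w$ reduces $w$ to the empty word by a sequence of moves. Each move inserts or deletes a relator, the inverse of a relator, or a pair of mutually inverse letters.

**Lemma 2.** *From a finite group presentation and a word $w$, one can compute in polynomial time a table with the following properties.*

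*(a) If $w\ne1$ in some finite quotient of the group, the table has a solution.*

*(b) If $w$ has a derivation with $\ell_0$ moves, the table has a refutation whose length is polynomial in $\ell_0$ and the input size.*

**Lemma 3.** *From a 3-SAT formula, one can compute in polynomial time a table that has a solution if the formula is unsatisfiable, and a refutation of polynomial length if it is satisfiable.*

These lemmas are proved in Appendices A and B.

Next we turn a table into matrices. Introduce a *block* of three coordinates for each letter and for each rule. A *link* from one block to another is labelled by a linear map $\phi$ of $(u_1,u_2,u_3)$. There are two kinds of links.

- The block of a rule $ab=c$ has links to the blocks of $a$, $b$ and $c$. Their maps are $(u_1,u_2,0)$, $(u_2,u_3,0)$ and $(u_1,u_3,0)$, respectively.
- The blocks of $\mathsf e$ and $\mathsf j$ have links to themselves. Their maps are $(u_1,u_1,0)$ and $(u_1,-u_1,0)$, respectively.

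Give each link an additional block of its own, and number all the blocks $1,\dots,m$. Define two $3m\times3m$ block matrices. The first is $\Theta=\mathrm{diag}(\mathbf I_3,2\mathbf I_3,\dots,m\mathbf I_3)$. The second is $\Phi$. For a link from block $j$ to block $i$, with map $\phi$ and additional block $l$, put $\Phi_{lj}=\mathbf I_3$ and $\Phi_{il}=\phi$. All other blocks of $\Phi$ are zero. Let $\pi:A^{3m}\to A^m$ select the first coordinate of each block.

The parameters of the network are

$$D=3m,\quad B=2D,\quad N=BD,\quad R=N-D,\quad L=2R=2N-B,\quad s=t^B.$$

Call the $D$ positions $jB+B-1$, $0\le j<D$, the *holes*. The other $R$ positions of $[0,N)$ form the *mask* $\mathcal M$.

For a $D\times B$ integer matrix $T$, indexed from zero, put

$$a_T=\sum_{j<D}\sum_{i<B}T_{ji}\,t^{jB+B-1-i}. \tag{3}$$

This is a Kronecker substitution. If the digits of $V$ in $[B,N)$ vanish, then the digits of $a_TV$ in the holes are $T$ times the first $B$ digits of $V$. A $D\times D$ matrix is padded on the right with zero columns before (3) is applied.

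Let $\Psi$ be the $D\times B$ matrix with a single nonzero entry, equal to one, in each row. In row $j$ this entry is in column $3j-3$ if $1\le j\le m$, and in column $B-1-j$ otherwise. Thus rows $1,\dots,m$ apply $\pi$ to the first $D$ digits, and the other rows select distinct digits in $[D,B)$. The constant term of $a_\Psi$ is one.

Name the eight inputs $J,J',V,V',X_5,\dots,X_8$, and put $p=2R+m-N$. The digit channel is as follows.

| User $k$ | Input | Received signal | Depth $L_k$ |
|---|---|---|---|
| 1 | $J$ | $J$ | $N-1$ |
| 2 | $J'$ | $J'$ | $N-1$ |
| 3 | $V$ | $a_\Psi V+J+J'$ | $2R$ |
| 4 | $V'$ | $a_\Psi V'+J+sJ'$ | $2R+B-1$ |
| 5 | $X_5$ | $X_5+t^D\big(J+tJ'+s^{D-1}(V+V')\big)$ | $R+N$ |
| 6 | $X_6$ | $X_6+t^p(J+a_{\mathbf I}V+a_{\mathbf I}V')$ | $2R+m$ |
| 7 | $X_7$ | $X_7+t^p(J+a_{\mathbf I}V+a_\Theta V')$ | $2R+m$ |
| 8 | $X_8$ | $X_8+t^p(J+a_{\mathbf I}V+a_\Phi V')$ | $2R+m$ |

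**Proposition 1.** *There is an absolute constant $C_1$ such that the following hold for every table and every $q\ge2$.*

*(a) $c_q\le R$.*

*(b) If the table has a solution, then $c_q=R$.*

*(c) If the table has a refutation of length $\ell$ and $q$ is coprime to $m!$, then*

$$c_q\le R-\frac1{(\ell+2)m^{C_1}}.$$

The proof occupies Appendices C–E. With it we can prove the main result.

**Theorem 1.** *Fix $K\ge8$ and $0<\varepsilon<1$. Given an integer $K\times K$ matrix $\mathbf H$, it is NP-hard to compute a number within $(\log\mathrm{SNR})^{1-\varepsilon}$ of $C(\mathbf H)$.*

*Proof:* Given a formula of size $\nu\ge2$, form the table of Lemma 3 and its digit channel. For an integer $b$ to be chosen, put

$$q=(m!)^b+1,\qquad h_{kj}=q^{L_k}a_{kj}(1/q). \tag{4}$$

These gains are integers. By Lemma 1 and Proposition 1, there is an absolute constant $c$ such that $\log\mathrm{SNR}\le\nu^c\log q$ and

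$$\begin{aligned}C(\mathbf H)&\ge R\log q-\nu^c&&\text{if the formula is unsatisfiable},\\ C(\mathbf H)&\le(R-\nu^{-c})\log q+\nu^c&&\text{if it is satisfiable}.\end{aligned}$$

Take $b$ to be a sufficiently large fixed power of $\nu$, depending on $\varepsilon$. Since $\log q\ge b$, we then have

$$2\nu^c+2(\nu^c\log q)^{1-\varepsilon}<\tfrac12\nu^{-c}\log q.$$

The matrix $\mathbf H$ is computable in polynomial time, and an approximation of the stated accuracy distinguishes the two cases.

For $K>8$, add isolated links of gain $q^R$. Each has capacity at least $R\log q$, so both bounds remain valid. ∎

**Corollary 1.** *Unless P = NP, there is no $K\ge8$ for which a polynomial-time algorithm approximates the max-min capacity within a number of bits depending only on $K$. The same holds for complex channels, and hence for the $K$-cell MIMO interfering broadcast channel.*

Indeed, the SNR in (4) can be made large enough for the allowed error in Theorem 1 to exceed any given constant. A complex channel with real gains is two uses of the real channel at the same SNR.

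## V. Undecidability of the High-SNR Slope

We use the following form of Slobodskoi's theorem [22]; see also [23, Sec. 2]. There is a finitely presented group in which the words equal to $1$ and the words that are nontrivial in some finite quotient are recursively inseparable. That is, no algorithm halts on every word, accepts all words of one kind and rejects all words of the other.

**Theorem 2.** *Fix $K\ge8$. The input is an integer $R$ and a $K\times K$ matrix $\mathbf H(\rho)$ of integer polynomials, and $\rho\to\infty$ through the integers. No algorithm halts on every input, accepts whenever*

$$C(\mathbf H(\rho))=R\log\rho+O(1), \tag{5}$$

*and rejects whenever*

$$\limsup_{\rho\to\infty}\frac{C(\mathbf H(\rho))}{\log\rho}<R. \tag{6}$$

*In particular, both properties are undecidable.*

*Proof:* Apply Lemma 2 to a word $w$ in Slobodskoi's group. Use the gains in (4), now with $q=m!\,\rho+1$, and add isolated links as before if $K>8$. The gains are integer polynomials in $\rho$, and $\log q=\log\rho+O(1)$.

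If $w$ is nontrivial in a finite quotient, Proposition 1(b) and Lemma 1 give (5). If $w=1$, the table has a refutation, so Proposition 1(c) and Lemma 1 give (6). An algorithm as in the statement would separate the two sets of words. ∎

**Remark 1:** The hard instances do not require exact gains. By Lemma 1, every gain of the eight-user channel may be changed by up to one. In particular, all 64 links may be taken to be nonzero.

**Remark 2:** The cases $3\le K\le7$ remain open. Theorem 1 is a worst-case statement about efficient algorithms. Neither theorem decides whether an algorithm with unrestricted running time can attain a constant gap for fixed $K$.

## VI. Appendix

### A. Proof of Lemma 2

We attach a sign to the word $w$, in the spirit of Slofstra's construction [24]. Add generators $\mathsf x,\mathsf y,\mathsf j$ and the relations

$$\mathsf x\mathsf y\mathsf x^{-1}\mathsf y^{-1}=\mathsf j,\qquad \mathsf x\,(w\mathsf yw^{-1})=(w\mathsf yw^{-1})\,\mathsf x.$$

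The letters of the table include $\mathsf e$, the generators and their formal inverses. For each word $g_1\cdots g_k$ that a move may insert, add new letters $p_2,\dots,p_{k-1}$ and rules $p_{i-1}g_i=p_i$, where $p_1=g_1$ and $p_k=\mathsf e$. Words of length less than two are first padded with $\mathsf e$. Finally, add the rules $a\mathsf e=a$ and $\mathsf ea=a$ for every letter $a$.

(a) Suppose that $w\neq1$ in a finite quotient $F$. Take a basis indexed by the functions $\sigma:F\to\{\pm1\}$, and let $F$ permute it by translation. Let $\mathsf y$ multiply the basis vector $\sigma$ by $\sigma(1)$, and let $\mathsf x$ flip the value $\sigma(1)$.

Then $\mathsf x$ and $\mathsf y$ anticommute. The matrix $w\mathsf yw^{-1}$ multiplies the basis vector $\sigma$ by $\sigma(w)$, so it commutes with $\mathsf x$. All relations hold with $\mathsf j=-\mathbf I$. Assigning the corresponding products to the letters $p_i$ gives a solution.

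(b) A derivation of $w$ converts the second relation into $\mathsf x\mathsf y=\mathsf y\mathsf x$. The first relation then gives a derivation of $\mathsf j$ of polynomial length.

To simulate it in the table, replace $\mathsf j$ by $\mathsf j\mathsf e$ and keep the final $\mathsf e$ throughout. To insert a word, create a letter $\mathsf e$ and expand it using the letters $p_i$. To delete a word, reverse these steps. Each move costs a number of steps linear in the length of the inserted or deleted word, and the process ends at $\mathsf e$. ∎

### B. Proof of Lemma 3

Let the formula have $r$ variables, and write it as a fan-in two formula of logarithmic depth. Barrington's theorem [20] gives, in polynomial time, a 5-cycle $\alpha\in S_5$ and a list of instructions $(i_l,\sigma_l^0,\sigma_l^1)$ with $\sigma_l^0,\sigma_l^1\in S_5$. For every $\xi\in\{0,1\}^r$, the ordered product $\prod_l\sigma_l^{\xi_{i_l}}$ is $\alpha$ if $\xi$ satisfies the formula, and is the identity otherwise.

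Take generators $f_i$, $c_\beta$ and $u_{i,\sigma,\tau}$, for $i\le r$ and $\beta,\sigma,\tau\in S_5$. Impose the relations

$$f_iu_{i,\sigma,\tau}f_i^{-1}=u_{i,\tau,\sigma},\qquad f_ju_{i,\sigma,\tau}f_j^{-1}=u_{i,\sigma,\tau}\quad(j\ne i),$$

$$u_{i,\sigma,\tau}\,c_\beta\,u_{i,\sigma,\tau}^{-1}=c_{\sigma\beta\sigma^{-1}},\qquad\prod_lu_{i_l,\sigma_l^0,\sigma_l^1}=1.$$

Fix $\beta$ not commuting with $\alpha$, and let $w=c_{\alpha\beta\alpha^{-1}}c_\beta^{-1}$.

Suppose that $\xi$ satisfies the formula. Conjugate the last relation by the product of those $f_i$ with $\xi_i=1$. The result is a word equal to $1$ whose $l$-th letter has first permutation index $\sigma_l^{\xi_{i_l}}$. Conjugating $c_\beta$ by this word, one letter at a time, gives $c_{\alpha\beta\alpha^{-1}}$. This is a derivation of $w$ with polynomially many moves.

Suppose that the formula is unsatisfiable. Consider the finite group of functions $\{0,1\}^r\to S_5$, extended by the coordinate flips of the cube. Send $f_i$ to the $i$-th flip. Send $u_{i,\sigma,\tau}$ to the function equal to $\sigma$ where $\xi_i=0$ and to $\tau$ where $\xi_i=1$. Send $c_\beta$ to the function equal to $\beta$ at the origin and to the identity elsewhere. All relations hold, and the image of $w$ is nontrivial.

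Lemma 2 now gives the table. ∎

### C. Proof of Proposition 1(a) and (b)

(a) By (2), $r_1\le H(J+J'\bmod t^{2R})\le2R-r_3$.

(b) Take a solution of size $n$, and regard the elements of $A$ as row vectors. Assign a subgroup of $A^3$ to each block:

- for a letter $a$, take $\{(u,uM_a,0):u\in A\}$;
- for a rule $ab=c$, take $\{(u,uM_a,uM_c):u\in A\}$;
- for the additional block of a link, take the subgroup of the block where the link starts.

Let $\mathcal V\subseteq A^D$ be the product of these subgroups. Both $\Theta$ and $\Phi$ map $\mathcal V$ into itself, and $\pi$ maps $\mathcal V$ bijectively onto $A^m$.

Let $J$ and $J'$ be uniform on the mask and zero elsewhere. For each of $V$ and $V'$, let the first $D$ digits be uniform on $\mathcal V$. Let the digits in $[B,N)$ be zero, and let all other digits be independent and uniform. Let $X_5,\dots,X_8$ be uniform.

Users 1 and 2 have rate $R$. At receivers 3 and 4, the interference makes the mask digits uniform. The holes are uniform by (3) and the choice of $\Psi$. The digits from $N$ on are uniform given the earlier ones, because $a_\Psi$ has constant term one. Thus $Y_3$ and $Y_4$ are uniform, and so are $Y_5,\dots,Y_8$.

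It remains to compute the entropy of the interference. At receivers 3 and 4 it is $R$ and $R+B-1$.

At receiver 5, the expression in parentheses is seen modulo $t^L$. The term $J+tJ'$ is uniform on $[0,N)$, and $s^{D-1}(V+V')$ vanishes on $[N,L)$. The entropy is therefore $N$.

At receivers 6–8, the expression in parentheses is seen modulo $t^N$. Its mask digits are uniform, and its holes are independently uniform on $\mathcal V$. The entropy is $R+m$.

In every case, (2) gives $r_k=R$. ∎

### D. Auxiliary Entropy Inequalities

For random elements of a finite abelian group, define

$$d(X|Y)=H(X\oplus Y)-H(Y)\ge0.$$

This quantity depends only on the two laws. For uniform laws on subgroups, it vanishes exactly when the first subgroup is contained in the second. The next lemma collects standard facts [16], [17], with proofs for completeness.

**Lemma 4.** *The following hold.*

*(a) $d(X|Y\oplus Z)\le d(X|Y)$ and $H(X\oplus Z)\le H(Y\oplus Z)+d(X|Y)$.*

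*(b) $d(X|Z)\le d(X|Y)+d(Y|Z)$ and $d(X\oplus X'|Y)\le d(X|Y)+d(X'|Y)$.*

*(c) $d(\phi X|\phi Y)\le d(X|Y)$ for every homomorphism $\phi$.*

*(d) $d(Y|X)=d(X|Y)+H(Y)-H(X)$.*

*(e) For any joint law of $X_1,X_2$,*

$$\begin{aligned}d(X_1+X_2|Y_1\oplus Y_2)&\le d(X_1|Y_1)+d(X_2|Y_2),\\ d(X_1+X_2|Y)&\le d(X_1|Y)+d(X_2|Y)+d(Y|Y).\end{aligned}$$

*(f) $d(-X|X)\le2d(X|X)$.*

*Proof:* For independent $X,Y$ we have $d(X|Y)=I(X;X+Y)$. Data processing gives (c) and the first part of (a). The second part follows from $H(X\oplus Z)\le H(X\oplus Y\oplus Z)$. Part (b) follows from (a), and (d) follows from the definition.

For (e), take $Y_1,Y_2$ independent of each other and of $(X_1,X_2)$. By subadditivity,

$$I(X_1,X_2;X_1+Y_1,X_2+Y_2)\le d(X_1|Y_1)+d(X_2|Y_2).$$

Data processing gives the first inequality. The second follows from $d(X|Y)\le d(X|Y\oplus Y)+d(Y|Y)$.

For (f), three independent copies $X,X',X''$ satisfy

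$$H(X-X')+H(X'')\le H(X+X'',X'+X'')\le2H(X\oplus X).\qquad∎$$

Let $G=A[t]/t^L$. For a random element $X$ of $G$, define its *profile* by $g_i(X)=H(X_i\mid X_0,\dots,X_{i-1})$, $0\le i<L$. These numbers lie between zero and one and sum to $H(X)$. They satisfy

$$g_i(X\oplus Y)\ge g_i(Y),\qquad g_{i+1}(tX)=g_i(X),\qquad g_i(X)\le g_i(Y)+d(X|Y). \tag{7}$$

The first inequality follows by conditioning on the summand $X$. For the third, the nonnegative numbers $g_i(X\oplus Y)-g_i(Y)$ sum to $d(X|Y)$, and $g_i(X)\le g_i(X\oplus Y)$.

### E. Proof of Proposition 1(c)

Fix a block length and independent inputs, and put $\eta=R-\min_kr_k\ge0$. We use the following conventions.

- $\alpha\lesssim\beta$ means $\alpha\le\beta+m^C\eta$ for an absolute constant $C$, and $\approx$ means that both directions hold.
- $X\preceq Y$ means $d(X|Y)\lesssim0$.
- $X$ has *shape* $\mathcal P$ if $g_i(X)\approx1$ for $i\in\mathcal P$ and $g_i(X)\approx0$ for $i\notin\mathcal P$.

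The constant $C$ increases only a bounded number of times. Until the last paragraph of the proof, each iteration of Lemma 4 has polynomially many steps in $m$, and its errors add. By Lemma 4(d), $X\preceq Y$ and $H(X)\approx H(Y)$ together imply $Y\preceq X$.

Regard $J,J',V,V'$ as elements of $G$. Receivers 1 and 2 give

$$H(J\bmod t^{N-1})\gtrsim R,\qquad H(J'\bmod t^{N-1})\gtrsim R. \tag{8}$$

At every other receiver, (2) bounds the entropy of the interference by $L_k-R+\eta$. Hence

$$H(J+J')\lesssim R,\qquad H(J+sJ')\lesssim R+B-1, \tag{9}$$

$$H\big(J+tJ'+s^{D-1}(V+V')\big)\lesssim N, \tag{10}$$

$$H(J+a_{\mathbf I}V+a_TV'\bmod t^N)\lesssim R+m,\qquad T\in\{\mathbf I,\Theta,\Phi\}. \tag{11}$$

The proof has six steps. The first four turn these inequalities into a test on vectors, and the last two show that a refutation makes the test fail.

**Step 1: $J$ has the shape of the mask.**

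By (8) and (9), $H(J)\approx H(J')\approx R$ and $J\preceq J'\preceq J$. In particular $J\preceq J$. By Lemma 4(a) and (c), we may replace $J'$ by an independent copy of $J$ in (9) and (10).

Put $f_i=g_i(J)$. Then $\sum_{i\ge N-1}f_i\lesssim0$, and (7) gives

$$\sum_{B\le i<L}\max\{f_{i-B}-f_i,0\}\le H(J\oplus sJ)-H(J)\lesssim B-1.$$

For $0\le b<B$, let $\mu_b=\max_{0\le j<D}f_{b+jB}$. The terms with $i\equiv b\pmod B$ contribute at least $\mu_b-f_{b+N}$ to the left side. Thus $\sum_b\mu_b\lesssim B-1$.

In $[0,N-1)$, the residue class $B-1$ has $D-1$ positions and every other class has $D$. Therefore

$$R\lesssim\sum_{i<N-1}f_i\le D\sum_b\mu_b-\mu_{B-1}\lesssim R-\mu_{B-1}.$$

So $f_i\approx0$ outside $\mathcal M$. Since $H(J)\approx|\mathcal M|$, the shape of $J$ is $\mathcal M$. By (7), (9) and (10), the shape of $J\oplus sJ$ is $\mathcal M\cup(\mathcal M+B)$, and the shape of $J\oplus tJ$ is $[0,N)$.

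The upper bounds in (9) are therefore attained up to the allowed error. By (2), $H(Y_k)\gtrsim L_k$ for $k=3,4$. Keeping the first $N$ digits gives

$$H(a_\Psi V+J+J'\bmod t^N)\gtrsim N,\qquad H(a_\Psi V'+J+sJ'\bmod t^N)\gtrsim N. \tag{12}$$

**Step 2: Extracting a single digit.**

The shape of $J$ does not imply that its holes vanish. They may be complicated functions of earlier digits. We therefore construct coordinates adapted to $J$. The next lemma imitates an intersection of subgroups by conditioning on differences, a device familiar from entropic sumset theory [17].

**Lemma 5.** *Let $r,b,k$ be positive integers with $r\le b$ and $(k+1)b\le L$. Suppose that $X$ has shape $\mathcal P=\{i+jb:0\le i<r,\ 0\le j<k\}$.*

*(a) If $t^{jb}Z\preceq X$ for $0\le j<k$, then $g_i(Z)\lesssim0$ for $i\ge r$. In particular $H(Z)\lesssim r$.*

*(b) Suppose also that $X\preceq X$ and $H(X\oplus t^bX)\lesssim(k+1)r$. Then there is $Z$ of shape $[0,r)$ such that $Z\preceq Z$ and $t^{jb}Z\preceq X$ for $0\le j<k$.*

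*Proof:* For any $Z$, put $\Delta(Z)=\sum_{j<k}d(t^{jb}Z|X)$. For each $i\in[r,L)$ there is $j<k$ with $i+jb\in[0,L)\setminus\mathcal P$. By (7), $g_i(Z)\lesssim\Delta(Z)$ for these $i$. This proves (a), and shows that every $Z$ satisfies

$$H(Z)\lesssim r+L\Delta(Z). \tag{13}$$

For (b), take independent copies $X^{(0)},\dots,X^{(k-1)}$ of $X$, and let

$$W=\big(X^{(j+1)}-t^bX^{(j)}\big)_{0\le j<k-1}.$$

Lemma 4(f) gives $-X\preceq X$, so each entry of $W$ has entropy $\lesssim(k+1)r$. The pair $(X^{(0)},W)$ determines all the copies. Hence

$$H(X^{(0)}\mid W)=kH(X)-H(W)\gtrsim k^2r-(k-1)(k+1)r=r.$$

Let $Z_w$ have the law of $X^{(0)}$ given $W=w$. Under this conditioning, $t^{jb}X^{(0)}$ and $X^{(j)}$ differ by a constant. Conditioning reduces entropy, so the average of $d(t^{jb}Z_w|X)$ is at most $d(X|X)$. Thus some $w$ satisfies

$$H(Z_w)-(L+1)\Delta(Z_w)\gtrsim r.$$

Put $Z=Z_w$. By (13), $\Delta(Z)\lesssim0$ and $H(Z)\approx r$. Part (a) gives the shape of $Z$. Applied to $Z\oplus Z$, it gives $H(Z\oplus Z)\lesssim r$, so $Z\preceq Z$. ∎

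Apply Lemma 5(b) to $J$ with $(r,b,k)=(B-1,B,D)$. We obtain $Z$ of shape $[0,B-1)$ with $Z\preceq Z$ and $s^jZ\preceq J$ for $j<D$.

It follows that $s^j(Z\oplus tZ)\preceq J\oplus tJ$ for $j<D$. Lemma 5(a), with $(r,b,k)=(B,B,D)$, gives $H(Z\oplus tZ)\lesssim B$. We can therefore apply Lemma 5(b) to $Z$ with $(r,b,k)=(1,1,B-1)$. This produces $E$ such that

$$E\text{ has shape }\{0\},\qquad E\preceq E,\qquad t^iE\preceq J\quad(i\in\mathcal M). \tag{14}$$

For $\mathcal P\subseteq[0,L)$, write $E_{\mathcal P}=\bigoplus_{i\in\mathcal P}t^iE$. By (7) and subadditivity, $E_{\mathcal P}$ has shape $\mathcal P$.

**Step 3: A change of coordinates.**

In the new coordinates, adding $E_{\mathcal P}$ simply erases the digits in $\mathcal P$.

**Lemma 6.** *There are a random variable $Q$ and random elements $\widetilde V,\widetilde V'$ of $G$, independent given $Q$, with the following property. For every $\mathcal P\subseteq[0,L)$ and all integer polynomials $a,a'$ with $\|a\|_1,\|a'\|_1\le D^2$,*

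$$H\big((aV+a'V')\oplus E_{\mathcal P}\big)\approx|\mathcal P|+H\Big(\big((a\widetilde V+a'\widetilde V')_i\big)_{i\notin\mathcal P}\ \Big|\ Q\Big).$$

*Proof:* Let $\tau:G\to G$ keep digit zero and set the other digits to zero. In $G\times G$, define

$$\Gamma_{\mathcal P}=\bigoplus_{i\in\mathcal P}t^i(E,\tau E),\qquad\Gamma=\Gamma_{[0,L)}.$$

Superscripts $1,2$ will denote the two components. By (14),

$$H(\Gamma)\approx H(\Gamma^1)\approx H(\Gamma^2)\approx L.$$

Lemma 4 and $E\preceq E$ give $\Gamma_{\mathcal P}\preceq\Gamma$ for every $\mathcal P$. In particular $t^j\Gamma\preceq\Gamma$, since $t^j\Gamma$ has the law of $\Gamma_{[j,L)}$. Parts (e) and (f) of that lemma then give $a\Gamma\preceq\Gamma$ and $a'\Gamma\preceq\Gamma$.

Let $\Gamma'$ be a copy of $\Gamma$, and take $V,V',\Gamma,\Gamma',\Gamma_{\mathcal P}$ independent. Define

$$Q=(V-\Gamma^1,\ V'-\Gamma'^1),\qquad\widetilde V=\Gamma^2,\qquad\widetilde V'=\Gamma'^2.$$

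The pairs $(V,\Gamma)$ and $(V',\Gamma')$ remain independent given $Q$.

Put $F=a\Gamma+a'\Gamma'+\Gamma_{\mathcal P}$, so that $F\preceq\Gamma$. For a further independent copy $\Gamma''$ and $c\in\{1,2\}$,

$$H(F\mid F^c)\le H\big(F+\Gamma''\mid(F+\Gamma'')^c\big)\le H(F+\Gamma'')-H(\Gamma^c)\lesssim0.$$

Consequently $H(F^1\mid Q)\approx H(F^2\mid Q)$. We evaluate the two sides.

First, $F^1$ differs from $aV+a'V'+\Gamma_{\mathcal P}^1$ by a function of $Q$. Moreover,

$$I(V,V';Q)=H(Q)-2H(\Gamma^1)\lesssim0.$$

Thus $H(F^1\mid Q)\approx H((aV+a'V')\oplus E_{\mathcal P})$.

Second, $F^2=a\widetilde V+a'\widetilde V'+\Gamma_{\mathcal P}^2$. The last term is independent of $(\widetilde V,\widetilde V',Q)$, vanishes outside $\mathcal P$, and has entropy $\approx|\mathcal P|$. So $H(F^2\mid Q)$ is approximately the right side of the claimed identity. ∎

**Step 4: The vector test.**

By (14), $E_{[0,N)}\preceq J\oplus tJ$. Then (10) gives $H(s^{D-1}V\oplus E_{[0,N)})\lesssim N$, and the same holds for $V'$. Apply Lemma 6 with $\mathcal P=[0,N)$. Since $L-(D-1)B=N$, we obtain

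$$H\big((\widetilde V_i,\widetilde V'_i)_{B\le i<N}\mid Q\big)\lesssim0. \tag{15}$$

Next take $\mathcal P=\mathcal M\cup[N,L)$, whose complement is the set of holes. Let $J^*$ be any of $J$, $J+J'$ and $J+sJ'$. Modulo $t^N$, we have $E_{\mathcal M}\preceq J^*$, and both have entropy $\approx R$. So $J^*\preceq E_{\mathcal M}$ modulo $t^N$ as well. By (7) and Lemma 4(a), every $Y$ satisfies

$$H(Y\oplus E_{\mathcal P})\approx L-N+H(Y\oplus J^*\bmod t^N).$$

Combining this with Lemma 6 gives

$$H\big((aV+a'V')\oplus J^*\bmod t^N\big)\approx R+H\big(\text{holes of }a\widetilde V+a'\widetilde V'\mid Q\big).$$

Let $v,v'\in A^D$ be the first $D$ digits of $\widetilde V,\widetilde V'$. Apply the last identity to (11) and (12), and use (3) and (15). From (11) we get $H(v+Tv'\mid Q)\lesssim m$. From (12), the $D$ digits selected by $\Psi$ have conditional entropy $\gtrsim D$. In particular $H(\pi v\mid Q)\gtrsim m$ and $H(\pi v'\mid Q)\gtrsim m$.

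For each value of $Q$, the quantities $m-H(\pi v)$, $m-H(\pi v')$ and $H(v+Tv')-H(\pi v)$ are nonnegative. Their averages are $\lesssim0$. We can therefore fix one value of $Q$ and obtain independent $v,v'$ with

$$H(\pi v)\gtrsim m,\qquad H(\pi v')\gtrsim m,\qquad H(v+Tv')\lesssim m\quad(T=\mathbf I,\Theta,\Phi). \tag{16}$$

**Step 5: Separating the blocks.**

By (16), $H(v)\approx H(v')\approx m$, $v\preceq v'$ and $Tv'\preceq v$. Put $\kappa(T)=d(Tv|v)$ for any $D\times D$ matrix $T$ over $\mathbb Z_q$. Then $\kappa(\mathbf I),\kappa(\Theta),\kappa(\Phi)\lesssim0$. Lemma 4 gives

$$\kappa(TT')\le\kappa(T)+\kappa(T'),\qquad\kappa(T+T')\le\kappa(T)+\kappa(T')+\kappa(\mathbf I),\qquad\kappa(-\mathbf I)\le2\kappa(\mathbf I).$$

It also gives $\kappa(T^{-1})=\kappa(T)$ for invertible $T$.

Since $q$ is coprime to $m!$, the projection onto block $i$ is

$$P_i=\prod_{j\ne i}(i-j)^{-1}(\Theta-j\mathbf I).$$

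Hence $\kappa(P_i)\lesssim0$ and $\kappa(P_i\Phi P_j)\lesssim0$.

Let $W_i\in A^3$ be block $i$ of $v$, with coordinates $W_i^1,W_i^2,W_i^3$. We have $\bigoplus_iP_iv\preceq v$, so $\sum_iH(W_i)\lesssim m$. Together with (16), this gives

$$H(W_i)\approx H(W_i^1)\approx1,\qquad\pm W_i\preceq W_i. \tag{17}$$

Projecting $P_i\Phi P_jv\preceq v$ onto block $i$ gives $\Phi_{ij}W_j\preceq W_i$. Apply this twice, passing through the additional block of a link. For every link from $j$ to $i$ with map $\phi$, we obtain

$$\phi W_j\preceq W_i. \tag{18}$$

**Step 6: Following the refutation.**

We now assign a number to each word. For an exact solution it would be the normalized entropy of $u(M-\mathbf I)$, where $M$ is the matrix of the word and $u$ is uniform.

Consider vectors over $A$ with coordinates $0,\dots,k$. For a letter $a$, let $Z_a[i,j]$ have entry $W_a^1$ at coordinate $i$, entry $-W_a^2$ at coordinate $j$, and zeros elsewhere. Let $U[0,k]$ have entries $U$ and $-U$ at coordinates $0$ and $k$, where $U$ is uniform on $A$. For a nonempty word, define

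$$\lambda(a_1\cdots a_k)=H\Big(U[0,k]\oplus\bigoplus_{l=1}^kZ_{a_l}[l-1,l]\Big)-k.$$

By (17) and (18), each of $Z_{\mathsf e}[0,1]$ and $(W_{\mathsf e}^1,-W_{\mathsf e}^1)$ is $\preceq$ the other. The same holds for $Z_{\mathsf j}[0,1]$ and $(W_{\mathsf j}^1,W_{\mathsf j}^1)$. Since $q$ is odd, the pair $(U+W_{\mathsf j}^1,-U+W_{\mathsf j}^1)$ determines both $U$ and $W_{\mathsf j}^1$. Therefore

$$\lambda(\mathsf e)\approx0,\qquad\lambda(\mathsf j)\approx1. \tag{19}$$

We claim that one step of a refutation changes $\lambda$ by $\lesssim0$ in absolute value, whatever the length of the word. Suppose that $ab$, occupying coordinates $i-1,i,i+1$, is replaced by $c$. Abbreviate

$$Z_a=Z_a[i-1,i],\qquad Z_b=Z_b[i,i+1],\qquad Z_c=Z_c[i-1,i+1].$$

Let $W$ be the block of this rule. On the same three coordinates, put

$$F_a=(W^1,-W^2,0),\qquad F_b=(0,W^2,-W^3),\qquad F_c=F_a+F_b.$$

By (17) and (18), $F_a\preceq Z_a\preceq F_a$, $F_c\preceq Z_c\preceq F_c$ and $\pm F_b\preceq Z_b$. Lemma 4(e) gives

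$$Z_c\preceq F_a+F_b\preceq Z_a\oplus Z_b,\qquad Z_a\preceq F_c-F_b\preceq Z_c\oplus Z_b.$$

Since $Z_b\preceq Z_b$, each of $Z_a\oplus Z_b$ and $Z_c\oplus Z_b$ is $\preceq$ the other.

Let $Y$ be the sum of the remaining terms in the definition of $\lambda$ for the longer word. Then

$$H(Y\oplus Z_a\oplus Z_b)\approx H(Y\oplus Z_c\oplus Z_b)\approx H(Y\oplus Z_c)+1.$$

In the last relation, the upper bound follows from $H(Z_b)\lesssim1$. For the lower bound, $Y\oplus Z_c$ vanishes at coordinate $i$, while $Z_b$ has entropy $\gtrsim1$ at that coordinate. Deleting the unused coordinate $i$ shows that the two words have approximately the same value of $\lambda$. This proves the claim.

Summing over the $\ell$ steps of the refutation and using (19), we obtain $1\le(\ell+2)m^{C_1}\eta$ for an absolute constant $C_1$. The block length and the inputs were arbitrary, so Proposition 1(c) follows. ∎
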